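\documentclass[11pt,reqno,a4paper]{article}
\usepackage[left=3cm,right=3cm,top=2.2cm,bottom=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath,mathtools,stmaryrd,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}

\begin{document}

\title{The Anomalous Exponents of the Kraichnan Model to First Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the expansions of the structure function exponents in the Kraichnan model that were predicted in 1995--96 for a small velocity exponent and for large space-dimension. The expansions hold for moments of every real order $p>2$. The proof rests on an exact flow equation, obtained by mollifying the tensor square of the scalar with the heat kernel.
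\end{abstract}

\noindent{\small\textit{Mathematics Subject Classification (2020) ---} Primary: 76F25, 60H15; Secondary: 76F30.\\
\textit{Keywords and phrases ---} Kraichnan model, passive scalar, intermittency, structure function, flow equation.}

\section{Introduction}
In 1968, Kraichnan proposed to study turbulent mixing by advecting a scalar with a Gaussian velocity field that is rough in space and white in time, see \cite{K68}. He later argued that the higher moments of the scalar increments in this model violate dimensional analysis, see \cite{K94}. In 1995, Gaw\k{e}dzki and Kupiainen \cite{GK} and Chertkov, Falkovich, Kolokolov and Lebedev \cite{CFKL} computed the deviation in two different limits. Their derivation of intermittency exponents from the equations of motion has become a cornerstone of turbulence theory.

Both computations are formal. They perturb homogeneous solutions, the so-called zero modes, of the equations for the correlation functions. These equations degenerate whenever two points meet, so the perturbation is singular. One also has to assume that the selected zero mode occurs in the solution and dominates its increments. In this paper, we prove the resulting formulas by a method that does not use zero modes.

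To be precise, consider the stationary state, in the limit $\nu\to0$, of
\begin{equation}\label{spde}
\dd\theta+\circ\,\dd W\cdot\nabla\theta=\nu\Delta\theta\,\dd\tau+\dd\widetilde W\qquad\text{on }\R^d,\ d\geq2.
\end{equation}
The velocity $W$ is incompressible and isotropic, and its increments over a small distance $r$ have variance of order $r^{\xi}$, $\xi\in(0,2)$. The forcing $\widetilde W$ is smooth in space. Let $S_p(r)$ be the $p$-th absolute moment of an increment of $\theta$ over the distance $r$, and set
\begin{equation}\label{exponents}
\zeta_p^-:=\liminf_{r\to0}\frac{\log S_p(r)}{\log r},\qquad \zeta_p^+:=\limsup_{r\to0}\frac{\log S_p(r)}{\log r}.
\end{equation}
Dimensional analysis suggests the value $p(2-\xi)/2$, which is correct for $p=2$. We show that, for every real $p>2$,
\begin{align}
\zeta_p^{\pm}&=\frac{p(2-\xi)}{2}-\frac{p(p-2)}{2(d+2)}\,\xi+O(\xi^2)&&\text{as }\xi\to0,\ d\text{ fixed},\label{GK}\\
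\zeta_p^{\pm}&=\frac{p(2-\xi)}{2}-\frac{p(p-2)}{2d}\,\xi+o(1/d)&&\text{as }d\to\infty,\ \xi\text{ fixed}.\label{CFKL}
\end{align}
For $p=4$ these are the predictions of \cite{GK} and \cite{CFKL}, and for even $p$ those of \cite{BGK} and \cite{CF}.

Our method resembles an idea from the work of Stannat and Wessels on the stochastic maximum principle \cite{SW}. They treat the second order terms of It\^o's calculus as linear functionals of the tensor square of the solution, regarded as a function on the doubled domain. They combine this with the restriction to the diagonal and a heat kernel mollification. Here, stationarity says that a linear expression in $\theta(x)\theta(y)$ is orthogonal to the Hessian kernel of every test functional. We choose functionals of $\nabla e^{t\Delta}\theta$ and keep the mollification parameter $t$ as an evolution variable. The velocity covariance is a superposition of Gaussians, so the pairing on the doubled domain can be computed and reduced to the diagonal.

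The outcome is the exact flow equation \eqref{flow}, whose coupling constant is $\xi/(d+2)$. If $\theta$ is replaced by an affine function on its right-hand side, the equation closes and yields the predicted exponents. It remains to justify this replacement. For small $\xi$, we use that the norm of the mollified gradient barely changes from one scale to the next. For large $d$, the individual errors are as large as the anomaly. They cancel because the ratio of the norms of the mollified Hessian and gradient concentrates.

We do not prove that $\zeta_p^-=\zeta_p^+$; both expansions hold for both exponents. The remainder in \eqref{CFKL} is expected to be $O(d^{-2})$, which we do not prove either. The limit $\xi\to2$, studied in \cite{SS}, is not considered.

The mathematical theory of the model goes back to Le Jan and Raimond \cite{LJR}, who constructed the solution without diffusivity. The stationary correlation functions were constructed by Eyink and Xin \cite{EX} and by Hakulinen \cite{H}. More recently, anomalous dissipation, sharp regularization and the Obukhov--Corrsin spectrum were established in \cite{R24,GGM,DGP,R25}. The scaling laws in these recent works concern second moments, for which there is no anomaly. In the physics literature, \eqref{GK} has been continued formally to higher orders in \cite{AAV,KM}, and the two expansions have been tested numerically in \cite{FMV,MM}. We know of no earlier proof of either of them.

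Some ingredients of our argument have relatives elsewhere. The main term of our flow equation reproduces the one-loop dimension of the powers of $|\nabla\theta|^2$ found in \cite{AAV}, and the use of a differential equation in the cutoff follows Polchinski \cite{P}. Exact formulas for Gaussian filters of products appear in \cite{J}. For time-independent random drifts, the evolution of gradients across scales is studied by homogenization in \cite{MOW,ABK}. For further background, see the survey \cite{FGV}.

Section \ref{notation} contains the assumptions. In Section \ref{states}, we construct stationary states and reduce the problem to the mollified gradient. In Section \ref{flowsection}, we derive the flow equation. We analyze it for small $\xi$ in Section \ref{small} and for large $d$ in Section \ref{large}. The main theorem is stated and proved in Section \ref{main}.

\section{Notation and Assumptions}\label{notation}
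Let $T_t:=e^{t\Delta}$, let $h_t$ be its kernel, and write $f_t:=T_tf$. Physical time is denoted by $\tau$. Tensors carry the Euclidean norm, and a colon denotes full contraction. For vectors with complex or operator entries, $X\cdot Y$ is bilinear and $X^2:=X\cdot X$. For a function $\Theta$ on $\R^d\times\R^d$, we set $\delta(\Theta)(x):=\Theta(x,x)$.

A random field $f$ is called homogeneous if its law is translation invariant. In this case, let
\begin{equation}
\|f\|_r^r:=\E\int_{[0,1]^d}|f(x)|^r\,\dd x.
\end{equation}
The operators $T_t$ are contractions for these norms. The smooth homogeneous fields below have derivatives with finite moments. They satisfy $\|f\|_r^r=\E|f(0)|^r$ and $\E[\partial_lf(0)]=0$, so we can integrate by parts under the expectation. Inside an expectation, fields are evaluated at the origin.

For $\sigma>0$, let $k$ be a centered Gaussian vector with covariance $I/(2\sigma)$, and define
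\begin{equation}\label{gammasigma}
\Gamma^\sigma(z):=\frac{2\sigma}{d-1}(\nabla^2-I\Delta)e^{-|z|^2/(4\sigma)}=\frac{2\sigma}{d-1}\E_k\big[(|k|^2I-k\otimes k)e^{\ii k\cdot z}\big].
\end{equation}
This is an isotropic, divergence-free covariance with $\Gamma^\sigma(0)=I$.

\begin{assumption}\label{ass}
\begin{enumerate}[label={(A\arabic*)}]
\item Let $d\geq2$, $\xi\in(0,2)$ and $\gamma:=2-\xi$.
\item Let $m(\dd\sigma)=\omega(\sigma)\sigma^{\xi/2-1}\dd\sigma$ be a finite measure on $(0,\infty)$, where $0\leq\omega\leq1$ and $\omega(\sigma)\to1$ as $\sigma\to0$. Let $W$ be a Brownian vector field with spatial covariance $\Gamma:=\int\Gamma^\sigma m(\dd\sigma)$, and set $Q:=\Gamma(0)-\Gamma$.
\item Let $\widetilde W$ be an independent scalar Brownian field whose spatial covariance is a radial Schwartz function $\chi\neq0$. If $d=2$, let $\int\chi=0$.
\end{enumerate}
\end{assumption}

\begin{remark}
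\begin{enumerate}
\item The function $\omega$ is the infrared cutoff. Let $\beta=(d+\xi)/2$ and $\omega(\sigma)=\beta\int_0^1y^{\beta-1}e^{-\sigma y}\dd y$. Then $\int_0^\infty\sigma^\beta\omega(\sigma)e^{-\sigma|k|^2}\dd\sigma$ is a multiple of $|k|^{-2}(1+|k|^2)^{-\beta}$, and we obtain the standard spectrum
\begin{equation}
\widehat\Gamma(k)=c\,(1+|k|^2)^{-(d+\xi)/2}\big(I-k\otimes k/|k|^2\big).
\end{equation}
The value of $c$ can be changed by rescaling time and $\chi$.
\item The condition for $d=2$ only serves to make the stationary variance finite.
\end{enumerate}
\end{remark}

\section{Stationary States}\label{states}
Let $\varphi=(\varphi_1,\dots,\varphi_N)$ be Schwartz functions, and let $F\in C^2(\R^N)$ have polynomially bounded second derivatives. The Hessian of $\theta\mapsto F(\langle\theta,\varphi\rangle)$ is the function
\begin{equation}
P(x,y):=\sum_{i,j}\partial_{ij}F(\langle\theta,\varphi\rangle)\varphi_i(x)\varphi_j(y)
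\end{equation}
on the doubled domain. We call a homogeneous, isotropic random field $\theta$ a \emph{stationary state} if $\|\theta\|_r<\infty$ for all $r<\infty$ and if, for all such $F$ and $\varphi$,
\begin{equation}\label{hopf}
\E\iint\theta(x)\theta(y)\,Q(x-y):\nabla_x\nabla_yP(x,y)\,\dd x\dd y=\E\iint\chi(x-y)P(x,y)\,\dd x\dd y.
\end{equation}
Our results hold for every stationary state. We first check that this notion covers the limit of vanishing diffusivity. As usual, we smooth the velocity below the dissipative scale: we restrict $m$ to $[\ell,\infty)$, where $\ell$ is arbitrary subject to $0<\ell^{\xi/2}\leq\nu\leq1$.

\begin{proposition}\label{existence}
The solution to the regularized equation \eqref{spde}, started from zero at time $-T$, converges as $T\to\infty$ to a stationary solution $\theta^{\nu,\ell}$. Its laws at a fixed time are tight in $L^r_{\mathrm{loc}}(\R^d)$ for every $r<\infty$, and every limit point as $\nu\to0$ is a stationary state.
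\end{proposition}

\begin{proof}
The regularized velocity is smooth, so the solution is given by stochastic characteristics, see \cite{Ku}, Chapter 6. Let $\mu_\tau$ be the conditional law, given $W$, of a particle that starts at the origin and moves with velocity $\dd W$ and diffusivity $\nu$. Given $W$, the value $\theta(0,0)$ is a centered Gaussian. By time reversal, its variance has the law of $\int_0^Tv_\tau\dd\tau$, where $v_\tau:=\iint\chi(y-y')\mu_\tau(\dd y)\mu_\tau(\dd y')\geq0$.

The separation of two particles has the generator $\operatorname{div}((Q+2\nu I)\nabla)$, with the regularized $Q$. Let $\mathcal P_\tau$ be its semigroup. On radial functions the generator is $r^{1-d}\partial_r(r^{d-1}Q_L\partial_r)$, where
\begin{equation}
Q_L(r)=2\nu+\int_\ell^\infty(1-e^{-r^2/(4\sigma)})\,m(\dd\sigma)\geq c\min(r,1)^\xi.
\end{equation}
The constant is uniform because $m((0,\ell))\leq2\nu/\xi$. By (A3), the function
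\begin{equation}
U(r):=\int_r^\infty\frac{\rho^{1-d}}{Q_L(\rho)}\int_0^\rho\chi(y)y^{d-1}\,\dd y\,\dd\rho
\end{equation}
vanishes at infinity and satisfies $|U|\leq C$ and $|U(0)-U(r)|\leq Cr^\gamma$, uniformly in $\nu$ and $\ell$. The generator maps $U$ to $-\chi$. Hence $\int_0^T\mathcal P_\tau\chi\,\dd\tau=U-\mathcal P_TU$, which converges to $U$ by uniform ellipticity. Thus the limit $T\to\infty$ exists in mean square and has covariance $U$.

Moreover, the conditional expectation of $\int_\tau^\infty v$ given $W$ up to time $\tau$ is at most $C$. Iterated conditioning gives $\E(\int_0^\infty v)^n\leq n!\,C^n$. Therefore all moments of $\theta^{\nu,\ell}$ are uniformly bounded. By the Cauchy--Schwarz inequality, $\E|\theta(x)-\theta(y)|^r\leq C_r|x-y|^{\gamma/2}$ for $r\geq2$. This is a uniform bound in a local fractional Sobolev space, which implies tightness.

Write $\Gamma(0)=c_0I$. In It\^o form,
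\begin{equation}
\dd\langle\theta,\varphi_i\rangle=(c_0/2+\nu)\langle\theta,\Delta\varphi_i\rangle\dd\tau+\langle\theta\nabla\varphi_i,\dd W\rangle+\langle\dd\widetilde W,\varphi_i\rangle.
\end{equation}
By homogeneity, $\E\sum_i\partial_iF\langle\theta,\Delta\varphi_i\rangle=-\E\sum_{i,j}\partial_{ij}F\langle\theta,\nabla\varphi_i\rangle\cdot\langle\theta,\nabla\varphi_j\rangle$. It\^o's formula and stationarity now give \eqref{hopf} with $Q+2\nu I$ in place of $Q$. The regularized coefficients converge uniformly, and the moment bounds allow us to pass to the limit.
\end{proof}

From now on, we fix a stationary state $\theta$ and $p>2$. We set $S_p(|z|):=\|\theta(\cdot+z)-\theta\|_p^p$ and
\begin{equation}
a(t):=\|\nabla\theta_t\|_p,\qquad b(t):=\sup_{0<s\leq t}(s/t)^{3/4}a(s).
\end{equation}
The function $a$ is non-increasing, and $a(s)\leq Cs^{-1/2}\|\theta\|_p$. Hence $a\leq b<\infty$. Furthermore, $a>0$: otherwise $\theta$ is constant in space, and the left-hand side of \eqref{hopf} vanishes for all $F$ and $\varphi$, whereas the right-hand side does not. In particular, $a$ is continuously differentiable.

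\begin{lemma}\label{reduction}
If all limit points of $-ta'(t)/a(t)$ as $t\to0$ lie in $[\beta_-,\beta_+]$, where $\beta_+<1/2$, then
\begin{equation}
p(1-2\beta_+)\leq\zeta_p^-\leq\zeta_p^+\leq p(1-2\beta_-).
\end{equation}
\end{lemma}

\begin{proof}
For every $\eta>0$ and small $t$, we have $ct^{-\beta_-+\eta}\leq a(t)\leq Ct^{-\beta_+-\eta}$. The first inequality follows from
\begin{equation}
S_p(r)^{1/p}\leq ra(r^2)+2\int_0^{r^2}\|\Delta\theta_s\|_p\dd s\leq ra(r^2)+C\int_0^{r^2}s^{-1/2}a(s/2)\,\dd s.
\end{equation}
Since $d\geq2$, every $z$ is a sum of at most $2+|z|/r$ vectors of length $r$. As $\int\nabla h_t=0$, we obtain
\begin{equation}
a(r^2)\leq S_p(r)^{1/p}\int|\nabla h_{r^2}(z)|(2+|z|/r)\,\dd z\leq Cr^{-1}S_p(r)^{1/p}.
\end{equation}
This gives the last inequality.
\end{proof}

The flow equation at scale $t$ involves all smaller scales. The next lemma will allow us to control them.

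\begin{lemma}\label{doubling}
Let $\beta<3/4$, and assume that $-ta'a^{p-1}\leq\beta b^p$ on $(0,t_0]$. Then $b=a$ on $(0,t_0]$, and $a(\lambda t)\leq\lambda^{-\beta}a(t)$ for $\lambda\in(0,1]$ and $t\leq t_0$.
\end{lemma}

\begin{proof}
The function $s^{3/4}a(s)$ tends to zero as $s\to0$, so it attains its maximum over $(0,t]$ at some point $s$. If $s<t$, then $b(s)=a(s)$ and $-sa'(s)/a(s)=3/4$, contrary to the assumption. Hence $b(t)=a(t)$. The second claim follows by integrating $-ta'/a\leq\beta$.
\end{proof}

\section{Flow Equation}\label{flowsection}
For $t>0$, we rescale the field by $\vartheta(x):=t^{-1/2}\theta(\sqrt t\,x)$ and set
\begin{equation}
G:=\nabla\vartheta_1,\qquad H:=\nabla^2\vartheta_1,\qquad J=(J_1,J_2):=(G,H).
\end{equation}
The dependence on $t$ is suppressed. Note that $\|\nabla\vartheta_s\|_p=a(st)$.

\subsection{Mollified Tensor Field}
Let $X:=\nabla_x$ and $Y:=\nabla_y$ act on the doubled domain, and let $K:=X+Y$ and $L:=X-Y$. For a polynomial $R$ and $u\in[0,1)$, define
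\begin{equation}
\br{R}_u:=T_{u/2}\,\delta\big(R(X,Y)\,\vartheta_{1-u}\otimes\vartheta_{1-u}\big)(0).
\end{equation}
A factor $K$ differentiates along the diagonal and can be moved onto $h_{u/2}$. Since $K^2/2-X^2-Y^2=-L^2/2$, we have
\begin{equation}\label{du}
\frac{\dd}{\dd u}\br{R}_u=-\frac12\br{L^2R}_u.
\end{equation}

Let $n$ be a standard Gaussian vector in $\R^d$. We use the abbreviations
\begin{equation}\label{symbols}
\begin{gathered}
Z(X):=(X,X\otimes X),\qquad A(k,k'):=(k\cdot k')(X\cdot Y)-(k\cdot Y)(k'\cdot X),\\
X_u:=X-\tfrac u2L=(1-u)X+\tfrac u2K,\qquad Y_u:=Y+\tfrac u2L=(1-u)Y+\tfrac u2K,
\end{gathered}
\end{equation}
and, with $V:=(K\cdot Y)X-(K\cdot X)Y$,
\begin{equation}\label{Au}
\begin{split}
A_u&:=A(\sqrt uK+\ii n,\sqrt uK-\ii n)\\
&\phantom{:}=|n|^2X\cdot Y-(n\cdot X)(n\cdot Y)+\ii\sqrt u\,n\cdot V+uA(K,K).
\end{split}
\end{equation}
Finally, let
\begin{equation}\label{Bu}
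B_u:=\frac1{d-1}\E_n\Big[A_u\,Z\big(X_u+\tfrac\ii2\sqrt u\,n\big)\otimes Z\big(Y_u-\tfrac\ii2\sqrt u\,n\big)\Big],\qquad\cB_u:=\br{B_u}_u.
\end{equation}
Terms that are odd in $\sqrt u$ are odd in $n$. Hence $B_u$ is a real polynomial in $u$, $X$ and $Y$. Moreover,
\begin{equation}
B_0=(X\cdot Y)\,Z(X)\otimes Z(Y),\qquad\cB_0=\sum_l\partial_lJ\otimes\partial_lJ.
\end{equation}

\begin{proposition}\label{tensor}
Let $\varphi$ be the vector of Schwartz functions with $\langle\vartheta,\varphi\rangle=J(0)$, and let $u=2/(\sigma+2)$. Then
\begin{equation}
\iint\vartheta(x)\vartheta(y)\sum_{i,j}\Gamma^\sigma_{ij}(x-y)\,\partial_i\varphi(x)\otimes\partial_j\varphi(y)\,\dd x\dd y=(1-u)^{d/2+1}\cB_u.
\end{equation}
\end{proposition}

\begin{proof}
Each side pairs $\vartheta\otimes\vartheta$ with a Schwartz function on $\R^{2d}$. It therefore suffices to replace $\vartheta\otimes\vartheta$ by $e^{X\cdot x+Y\cdot y}$ with $X,Y\in\ii\R^d$. By \eqref{gammasigma}, the left-hand side becomes
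\begin{equation}
\frac{2\sigma}{d-1}\E_k\Big[A(\ii k,-\ii k)\,Z(X+\ii k)\otimes Z(Y-\ii k)\,e^{(X+\ii k)^2+(Y-\ii k)^2}\Big].
\end{equation}
Including the density of $k$, the exponent is $-(\sigma+2)|k|^2+2\ii k\cdot L+X^2+Y^2$. Completing the square leads to the substitution $\ii k=-\frac u2L+\frac\ii2\sqrt u\,n$ and to the factor
\begin{equation}
(1-u)^{d/2}e^{X^2+Y^2-uL^2/2}=(1-u)^{d/2}e^{(1-u)(X^2+Y^2)+uK^2/2}.
\end{equation}
The form $A$ does not change if a multiple of $X$ is added to its first argument, or a multiple of $Y$ to its second. Thus
\begin{equation}
A(\ii k,-\ii k)=A(\ii k+uX,-\ii k+uY)=\tfrac u4A_u.
\end{equation}
Since $\sigma u/2=1-u$, the claim follows.
\end{proof}

We denote the blocks of $B_u$ by $B^{ij}_u$, $i,j\in\{1,2\}$. Evaluating the Gaussian moments gives
\begin{equation}\label{B11}
\begin{split}
B_u^{11}={}&(X\cdot Y)\,X_u\otimes Y_u+\frac u4\Lambda\\
&+\frac u{d-1}\Big[A(K,K)\Big(X_u\otimes Y_u+\frac u4I\Big)+\frac12(X_u\otimes V-V\otimes Y_u)\Big],
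\end{split}
\end{equation}
where
\begin{equation}
\Lambda:=\frac{(d+1)(X\cdot Y)I-X\otimes Y-Y\otimes X}{d-1},\qquad\operatorname{tr}\Lambda=(d+2)X\cdot Y.
\end{equation}

\subsection{Evolution in the Mollification Parameter}
With $u=2t/(\sigma+2t)$, define
\begin{equation}
\kappa(t):=\int\big(1-(1-u)^{d/2+1}\big)m(\dd\sigma),\qquad\varepsilon(t):=\frac1{\kappa(t)}\int u(1-u)^{d/2+1}m(\dd\sigma).
\end{equation}
Let $\pi_t$ be the law of $u$ under the normalization of the measure $u(1-u)^{d/2+1}m(\dd\sigma)$. Let $\pi$ be the Beta distribution with density proportional to $u^{-\xi/2}(1-u)^{(d+\xi)/2}$, and let
\begin{equation}
\varepsilon:=\frac{\xi}{d+2}.
\end{equation}

\begin{proposition}\label{flowprop}
Let $F$ be a $C^2$ function of $J$ with polynomially bounded second derivatives. Then
\begin{equation}\label{flow}
\begin{split}
-t\frac{\dd}{\dd t}\E F(J)+\frac12\E[\partial_HF(J):H]&=\E[F''(J):\cB_0]\\
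&=\varepsilon(t)\int_0^1\E\Big[F''(J):\frac{\cB_u-\cB_0}u\Big]\pi_t(\dd u)+\E[F''(J):\Xi_t],
\end{split}
\end{equation}
where $\Xi_t$ is deterministic. As $t\to0$, we have $\Xi_t\to0$ and $\varepsilon(t)\to\varepsilon$. The density $\dd\pi_t/\dd\pi$ converges to $1$ pointwise and is at most $2$ for small $t$.
\end{proposition}

\begin{proof}
At the origin, $t\partial_tJ=\Delta J+(0,H/2)$. Integration by parts yields the first equality.

Now use \eqref{hopf} with the test functions $\varphi^t$ for which $\langle\theta,\varphi^t\rangle=J(0)$. We have $Q=\int(I-\Gamma^\sigma)m(\dd\sigma)$ and $\Gamma^\sigma(\sqrt t\,z)=\Gamma^{\sigma/t}(z)$. Proposition \ref{tensor} therefore gives
\begin{equation}
\int\E\big[F''(J):\big(\cB_0-(1-u)^{d/2+1}\cB_u\big)\big]m(\dd\sigma)=t\,\E[F''(J)]:\iint\chi(x-y)\,\varphi^t(x)\otimes\varphi^t(y)\,\dd x\dd y.
\end{equation}
Adding and subtracting $(1-u)^{d/2+1}\cB_0$ and dividing by $\kappa(t)$, we obtain the second equality. Here $\Xi_t$ is $t/\kappa(t)$ times the double integral, which stays bounded because $\chi$ is smooth.

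If $\omega\equiv1$, then $\kappa$ is a multiple of $t^{\xi/2}$. Since $t\partial_t\log(1-u)=-u$, in that case $(d/2+1)\varepsilon(t)=t\kappa'/\kappa=\xi/2$. For general $\omega$, substitute $\sigma=t\sigma'$ and use dominated convergence. This shows that $\varepsilon(t)\to\varepsilon$ and $t/\kappa(t)\to0$. Finally, $\dd\pi_t/\dd\pi$ is the normalization of $\omega(2t(1-u)/u)$.
\end{proof}

The main test function is $F=|G|^p$. Let $w:=|G|^{p-2}$ and $e:=G(0)/|G(0)|$, where $e$ is any unit vector if $G(0)=0$. The only non-zero block of $F''$ is
\begin{equation}\label{mainterm}
\Psi:=pw\big(I+(p-2)e\otimes e\big),\qquad\text{and}\qquad\E\big[\Psi:\br{\Lambda}_0\big]=p(d+p)a^p.
\end{equation}

\section{Passing to the Limit of a Small Velocity Exponent}\label{small}
In this section, $\xi\leq1$, and constants depend only on $d$ and $p$.

\begin{proposition}\label{smallprop}
There are $\xi_0,C>0$ such that, for $\xi\leq\xi_0$,
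\begin{equation}
\limsup_{t\to0}\Big|\frac{-ta'(t)}{a(t)}-\frac{\varepsilon(d+p)}4\Big|\leq C\xi^2.
\end{equation}
\end{proposition}

The proof requires a pointwise estimate. We write $\cB^{11}_u[\psi,\psi']$ for the bilinear form obtained by replacing $\vartheta\otimes\vartheta$ with $\psi\otimes\psi'$, and we set
\begin{equation}
\cE_\lambda[\psi]:=T_{1-\lambda}|\nabla\psi_\lambda|^2(0),\qquad\lambda\in(0,1).
\end{equation}
By \eqref{symbols} and \eqref{B11},
\begin{equation}\label{structure}
B_u^{11}=(1-u)^2(X\cdot Y)\,X\otimes Y+\frac u4\Lambda+uR_u.
\end{equation}
Each entry of $R_u$ is a sum, with coefficients polynomial in $u$, of terms $X_iY_j$ multiplied by two or four components of $(1-u)X$, $(1-u)Y$ and $K$.

\begin{lemma}\label{pointwise}
For $u\in(0,1)$ and $\lambda=(1-u)/4$, we have
\begin{equation}
\big|\cB^{11}_u[\psi,\psi]-\cB^{11}_0[\psi,\psi]\big|\leq Cu\,\cE_\lambda[\psi].
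\end{equation}
\end{lemma}

\begin{proof}
For $s\geq2\lambda$ and a multi-index $\alpha$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{smoothing}
|\partial^\alpha\nabla\psi_s|^2\leq C_\alpha s^{-|\alpha|}\,T_{s-\lambda}|\nabla\psi_\lambda|^2.
\end{equation}
In particular, $|\cB^{11}_0[\psi,\psi]|\leq C\cE_\lambda[\psi]$.

Let $u\geq1/2$. We move the factors $K$ in \eqref{structure} onto $h_{u/2}$, whose derivatives are bounded by $Ch_u$. Every other additional derivative comes with a factor $1-u$, which compensates the loss in \eqref{smoothing}. Hence each term is bounded by $CT_uT_{1-u-\lambda}|\nabla\psi_\lambda|^2(0)=C\cE_\lambda[\psi]$.

Let $u<1/2$. We differentiate $\cB^{11}_v$ in $v\in[0,u]$ using \eqref{du}, and expand $K=X+Y$. By \eqref{smoothing}, the derivative is bounded by $CT_{1-v/2-\lambda}|\nabla\psi_\lambda|^2(0)$. This is at most $C\cE_\lambda[\psi]$, because $h_s\leq(s'/s)^{d/2}h_{s'}$ for $s\leq s'$.
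\end{proof}

\begin{proof}[Proof of Proposition \ref{smallprop}]
We have $\|\cE_\lambda[\vartheta]\|_{p/2}\leq a(\lambda t)^2\leq\lambda^{-3/2}b^2$, and $\int(1-u)^{-3/2}\pi(\dd u)\leq C$ since $d\geq2$. Apply \eqref{flow} to $F=|G|^p$. The forcing term is $o(a^p)$ as $t\to0$, because $a(t)\geq a(1)>0$. Lemma \ref{pointwise} and H\"older's inequality yield $-ta'a^{p-1}\leq C_0\xi b^p$ for small $t$. If $2C_0\xi\leq1$, then Lemma \ref{doubling} gives, for small $t$,
\begin{equation}\label{slow}
a(\lambda t)^2-a(t)^2\leq(\lambda^{-2C_0\xi}-1)a(t)^2\leq2C_0\xi\lambda^{-1}a(t)^2,\qquad\lambda\in(0,1].
\end{equation}

Now decompose $\vartheta=\psi^0+\psi$, where $\psi^0(x):=G(0)\cdot x$. Since $T_{1-\lambda}\nabla\vartheta_\lambda=G$, we have $\cE_\lambda[\psi]=\cE_\lambda[\vartheta]-|G(0)|^2$. By H\"older's inequality and \eqref{slow},
\begin{equation}\label{affine}
\E\big[w\,\cE_\lambda[\psi]\big]\leq a^{p-2}\big(a(\lambda t)^2-a^2\big)\leq C\xi\lambda^{-1}a^p.
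\end{equation}
We expand $u^{-1}\E[\Psi:(\cB^{11}_u-\cB^{11}_0)]$ bilinearly. By \eqref{structure} and \eqref{mainterm}, the pair $(\psi^0,\psi^0)$ contributes exactly $p(d+p)a^p/4$. By Lemma \ref{pointwise} and \eqref{affine}, the pair $(\psi,\psi)$ contributes at most $C\xi(1-u)^{-1}a^p$ in absolute value.

It remains to estimate the mixed pairs. For these, $\cB^{11}_0$ and the first term of \eqref{structure} vanish. After division by $u$, the second and third terms produce bounded multiples of
\begin{equation}
G_i\,(\partial_j\vartheta_{1-u/2}-\partial_j\vartheta_1)=-G_i\int_{1-u/2}^1\Delta\partial_j\vartheta_s\,\dd s\qquad\text{and}\qquad G_i\,\partial_j\partial^\alpha\vartheta_{1-u/2},\quad|\alpha|\in\{2,4\},
\end{equation}
evaluated at the origin. It thus suffices to consider $G_i\,\partial_j\partial^\alpha\vartheta_s$ with $s\in[1/2,1]$ and $|\alpha|\in\{2,4\}$. As a function of $G$, the product $\Psi G_i$ is $C^1$ with derivative bounded by $Cw$. Integrating by parts once,
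\begin{equation}
\big|\E[\Psi G_i\,\partial_j\partial^\alpha\vartheta_s]\big|\leq C\,\E\big[w|H||\partial^\alpha\vartheta_s|\big]\leq C\,\E\big[w\,\cE_{1/4}[\psi]\big]\leq C\xi a^p.
\end{equation}
In the second step we used \eqref{smoothing} and the fact that the derivatives of $\vartheta$ and $\psi$ of order at least two agree.

Altogether, the integral in \eqref{flow} differs from $p(d+p)a^p/4$ by at most $C\xi a^p$. Since $\varepsilon(t)\to\varepsilon\leq\xi$, division by $pa^p$ proves the claim.
\end{proof}

\section{Passing to the Limit of Large Dimension}\label{large}
In this section, $\xi$ and $p$ are fixed, and constants do not depend on $d$. For each $d$, we choose arbitrary data satisfying Assumption \ref{ass} and a stationary state. We write $x=O(y)$ if $|x|\leq Cy$ for all large $d$ and all $t$ below a threshold, which may depend on $d$. We write $x=o(y)$ if $\lim_{d\to\infty}\limsup_{t\to0}|x|/y=0$.

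\begin{proposition}\label{largeprop}
We have
\begin{equation}
\frac{-ta'(t)}{a(t)}=\frac{\varepsilon(d+p)}4+o(1/d).
\end{equation}
\end{proposition}

The proof is given at the end of the section.

\subsection{Dimension-Free Estimates}
The following inequalities are standard. We include proofs to show that the constants do not depend on the dimension.

\begin{lemma}\label{heat}
Let $f$ be a smooth homogeneous tensor field. For $r\geq2$,
\begin{equation}\label{heat1}
\begin{gathered}
\|\nabla T_sf\|_r\leq(2s)^{-1/2}\|f\|_r,\qquad\|\Delta f\|_r^2\leq(r-1)\|\nabla f\|_r\|\nabla\Delta f\|_r,\\
\|\Delta T_sf\|_r\leq C_rs^{-1}\|f\|_r.
\end{gathered}
\end{equation}
For $r>1$,
\begin{equation}\label{heat2}
\|\nabla f\|_r^2\leq C_r\|f\|_r\|\Delta f\|_r,\qquad\|\Delta f\|_r^2\leq4\|f\|_r\|\Delta^2f\|_r.
\end{equation}
\end{lemma}

\begin{proof}
Bessel's inequality for the Gaussian measure gives $|\nabla T_sf|^2\leq(2s)^{-1}T_s|f|^2$, and hence the first estimate. The second follows by integrating by parts in $\E[|\Delta f|^{r-2}\Delta f:\Delta f]$. The number $N:=\sup_ss\|\Delta T_sf\|_r$ is finite, and the first two estimates imply $N^2\leq\sqrt2(r-1)N\|f\|_r$. This proves \eqref{heat1}.

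For $r\geq2$, the first inequality in \eqref{heat2} follows by differentiating $f=T_sf-\int_0^sT_{s'}\Delta f\,\dd s'$ in space and optimizing over $s$. For $r<2$, let $\rho:=(|f|^2+\eta)^{1/2}$. Integration by parts gives $(r-1)\E[\rho^{r-2}|\nabla f|^2]\leq\E[\rho^{r-1}|\Delta f|]$, and H\"older's inequality gives $\|\nabla f\|_r^2\leq\|\rho\|_r^{2-r}\E[\rho^{r-2}|\nabla f|^2]$. Now let $\eta\to0$. Finally, Taylor's formula for $T_sf$ yields $\|\Delta f\|_r\leq2s^{-1}\|f\|_r+\frac s2\|\Delta^2f\|_r$.
\end{proof}

Since $\|\nabla\vartheta_{1/4}\|_p\leq Cb$, the estimates \eqref{heat1} imply
\begin{equation}\label{jets}
\|\nabla^l\Delta^{l'}\vartheta_s\|_p\leq C_{l,l'}\,b,\qquad l+l'\geq1,\quad s\in[1/2,2].
\end{equation}
By the Cauchy--Schwarz inequality, a contraction of several tensors, none of which is contracted with itself, is bounded by the product of their norms. This has the following consequence. Let $R$ be a monomial in $X^2$, $X\cdot Y$, $Y^2$ and in contractions of $X$ and $Y$ with further tensors. These tensors may be random and may be contracted with one another, but not with themselves. If $R$ contains both $X$ and $Y$, then
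\begin{equation}\label{tame}
|\br{R}_u|\leq(\text{product of the norms of these tensors})\cdot N,\qquad\|N\|_{p/2}\leq Cb^2,
\end{equation}
for $u\leq1/2$. Here $C$ depends on the degree of $R$, which is bounded in all that follows. By \eqref{du}, the same bound holds for derivatives in $u$.

The range $u>1/2$ is negligible. Indeed, $B_u$ consists of polynomially many (in $d$) coordinate monomials. Each of them is $X_iY_j$ times components of $(1-u)X$, $(1-u)Y$ and $K$. We distribute the derivatives as in Lemma \ref{pointwise} and use $\|\partial_lh_s\|_{L^1}\leq s^{-1/2}$. This gives
\begin{equation}
\|\cB_u-\cB_0\|_{p/2}\leq Cd^{C}u(1-u)^{-3/2}b^2,\qquad u\in(0,1).
\end{equation}
The density of $\pi$ is at most $Cd\,u^{-\xi/2}(1-u)^{d/2}$, so the contribution of $u>1/2$ is exponentially small. Consequently, if the operator norm of $F''(J)$ is at most $C|J|^{p-2}$, then Proposition \ref{flowprop} yields
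\begin{equation}\label{flowd}
-t\frac{\dd}{\dd t}\E F+\frac12\E[\partial_HF:H]=\varepsilon\int_0^{1/2}\E\Big[F'':\frac{\cB_u-\cB_0}u\Big]\pi(\dd u)+O(d^{-2}b^p).
\end{equation}
We will also use the moments
\begin{equation}\label{beta}
\int_0^1u\,\pi(\dd u)=\frac{\gamma}{d+4},\qquad\int_0^1u^2\,\pi(\dd u)\leq Cd^{-2}.
\end{equation}

\subsection{Expansion of the Flow Equation}
Let $q_i:=|\nabla^i\vartheta_1|^2$, $i=1,2,3$, and define the field
\begin{equation}
D(s):=s|\nabla^2\vartheta_s|^2-\frac\xi4|\nabla\vartheta_s|^2.
\end{equation}
We write $D:=D(1)=q_2-\frac\xi4q_1$ and $\dot D:=\partial_sD(1)$. Below, $\partial_e$ is the derivative in the fixed direction $e$.

\begin{lemma}\label{fine}
For large $d$ and small $t$, we have $b=a$ and
\begin{equation}\label{fineeq}
-ta'a^{p-1}=\varepsilon\Big(\frac{d+p}4a^p+\E[w\rho_1]+(p-2)\E[w\rho_2]\Big)+O(d^{-2}a^p),
\end{equation}
where
\begin{align}
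\rho_1&:=\tfrac14\Delta q_1+\tfrac12\Delta D-\dot D,\\
\rho_2&:=G\cdot(\partial_eH)e-|He|^2-He\cdot(\Delta H)e+|\partial_eH|^2.
\end{align}
In particular, $-ta'/a=\xi/4+O(1/d)$.
\end{lemma}

\begin{proof}
We use \eqref{flowd} with $F=|G|^p$. We contract the three terms of \eqref{B11} with $I+(p-2)e\otimes e$, subtract their values at $u=0$, and divide by $u$. The errors are estimated in $L^{p/2}$ by \eqref{tame}.

By \eqref{du} and Taylor's formula, the first term gives
\begin{equation}
\tfrac12\br{(X\cdot Y)L^2(1-X\cdot Y)}_0+\tfrac{p-2}2\br{(X\cdot Y)\big((e\cdot L)^2-L^2(e\cdot X)(e\cdot Y)\big)}_0,
\end{equation}
with an error of at most $Cub^2$. Expanding $L=X-Y$ shows that the second summand is $(p-2)\rho_2$. The second term of \eqref{B11} gives
\begin{equation}
\tfrac{d+p}4|G|^2-\tfrac{(d+2)u}8\br{(X\cdot Y)L^2}_0,
\end{equation}
with an error of at most $C(u+du^2)b^2$. The third term is bounded by $C(d^{-1}+u)b^2$.

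We integrate in $u$ using \eqref{beta}. All errors become $O(b^2/d)$. Besides $\frac{d+p}4|G|^2$ and $(p-2)\rho_2$, there remains
\begin{equation}
\br{(X\cdot Y)L^2\big(\tfrac{2+\xi}8-\tfrac12X\cdot Y\big)}_0=\Delta\big(\tfrac{2+\xi}8q_1-\tfrac12q_2\big)-\tfrac{2+\xi}2q_2+2q_3,
\end{equation}
where we used $L^2=K^2-4X\cdot Y$. The heat equation gives $\dot D-\Delta D=\frac{2+\xi}2q_2-2q_3$, so this expression equals $\rho_1$.

We have proved \eqref{fineeq} with the error $O(d^{-2}b^p)$. Since $\|\rho_i\|_{p/2}\leq Cb^2$, it follows that $-ta'a^{p-1}=\frac\xi4a^p+O(b^p/d)$. As $\xi/4<1/2$, Lemma \ref{doubling} shows that $b=a$.
\end{proof}

\subsection{Concentration of the Hessian}
We now use the flow equation for a function of both $G$ and $H$.

\begin{lemma}\label{concentration}
We have $\|D\|_{p/2}=o(a^2)$.
\end{lemma}

\begin{proof}
Fix $\eta\in(0,1)$, and let $F=g(q_1,q_2):=(D^2+\eta^2q_1^2)^{p/4}$. As a function of $J$, this is homogeneous of degree $p>2$ and smooth away from zero, hence $C^2$. With subscripts of $g$ denoting partial derivatives,
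\begin{equation}
F'':\cB_u=2\sum_ig_i\operatorname{tr}\cB_u^{ii}+4\sum_{i,j}g_{ij}\,(J_i\otimes J_j):\cB^{ij}_u,
\end{equation}
where $|g_i|\leq C_\eta|J|^{p-2}$ and $|g_{ij}|\leq C_\eta|J|^{p-4}$.

Consider the second sum. We expand $(J_i\otimes J_j):B^{ij}_u$ by Wick's theorem. A factor $d$ can only come from pairing the two entries of $|n|^2$ in \eqref{Au} with each other, and it is compensated by $1/(d-1)$. A copy of $J_2=H$ is contracted with itself only if both of its indices are attached to vectors $\sqrt u\,n$. This produces a factor $u|\operatorname{tr}H|\leq u\sqrt d\,|H|$, and it happens at most twice. All other contractions are covered by \eqref{tame}. Therefore
\begin{equation}
\big|\E\big[g_{ij}(J_i\otimes J_j):(\cB^{ij}_u-\cB^{ij}_0)\big]\big|\leq C_\eta\big(u\sqrt d+u^2d\big)a^p,\qquad u\leq1/2,
\end{equation}
and the second sum contributes at most $C_\eta d^{-1/2}a^p$ to \eqref{flowd}.

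For the first sum, we have
\begin{equation}
\operatorname{tr}B_u^{ii}=\frac1{d-1}\E_n\Big[A_u\Big(X_u\cdot Y_u+\frac\ii2\sqrt u\,n\cdot(Y_u-X_u)+\frac u4|n|^2\Big)^i\Big].
\end{equation}
If $R$ is a homogeneous polynomial of bounded degree, then $\E[|n|^{2l}R(n)]=d^l(1+O(1/d))\E[R(n)]$. It follows that $\operatorname{tr}B_u^{ii}$ equals $(X\cdot Y)(X\cdot Y+ud/4)^i$ plus a polynomial in $X^2$, $X\cdot Y$ and $Y^2$. The latter vanishes at $u=0$, and its coefficients are bounded by $Cu(1+ud)^2$. By \eqref{tame}, up to errors of at most $C(1+ud)^2a^2$ in $L^{p/2}$,
\begin{equation}
\frac{\operatorname{tr}(\cB^{11}_u-\cB^{11}_0)}u=\frac d4q_1,\qquad\frac{\operatorname{tr}(\cB^{22}_u-\cB^{22}_0)}u=\frac d2q_2+\frac{ud^2}{16}q_1.
\end{equation}
We insert this into \eqref{flowd} and use \eqref{beta} and $\frac12\partial_HF:H=g_2q_2$. This gives
\begin{equation}
-t\frac{\dd}{\dd t}\E F\leq\E\Big[\frac\xi2q_1\,g_1+\Big((\xi-1)q_2+\frac{\xi\gamma}8q_1\Big)g_2\Big]+C_\eta d^{-1/2}a^p.
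\end{equation}

The first order operator on the right maps $q_1$ to $\frac\xi2q_1$ and $D$ to $(\xi-1)D$. Hence the integrand equals
\begin{equation}
\frac p4F\Big(\xi-\gamma\frac{D^2}{D^2+\eta^2q_1^2}\Big)\leq\Big(\frac{p\xi}4-\frac{p\gamma}8\Big)F+C\eta^{p/2}|G|^p,
\end{equation}
where we distinguished the cases $|D|\geq\eta q_1$ and $|D|<\eta q_1$. By the last claim of Lemma \ref{fine}, the ratio $y:=\E F/a^p$ satisfies
\begin{equation}
-ty'\leq-\frac{p\gamma}{16}y+C\eta^{p/2}+C_\eta d^{-1/2}
\end{equation}
for large $d$ and small $t$. Gr\"onwall's inequality in the variable $\log(1/t)$ yields $\limsup_{t\to0}y\leq C\eta^{p/2}+C_\eta d^{-1/2}$. Since $|D|^{p/2}\leq F$, the claim follows by letting $d\to\infty$ and then $\eta\to0$.
\end{proof}

The remaining steps use no further information on the dynamics.

\begin{proof}[Proof of Proposition \ref{largeprop}]
By Lemma \ref{fine}, it suffices to show that $\E[w\rho_1]$ and $\E[w\rho_2]$ are $o(a^p)$. For $F=|G|^p$, the first equality in \eqref{flow} reads
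\begin{equation}
-ta'a^{p-1}=\frac\xi4a^p+\E[wD]+(p-2)\E[w|He|^2].
\end{equation}
Lemmas \ref{fine} and \ref{concentration} therefore imply
\begin{equation}\label{He}
\E[w|He|^2]=o(a^p).
\end{equation}
Since $|\nabla q_1|=2|G||He|$, we also obtain
\begin{equation}
\E|\nabla q_1|^{p/2}\leq C\big(\E[w|He|^2]\big)^{1/2}\big(\E|J|^p\big)^{1/2}=o(a^p).
\end{equation}

By Leibniz' rule and \eqref{jets}, all fields $\nabla^l\Delta^{l'}q_1$ and $\nabla^l\Delta^{l'}D$ of bounded order are $O(a^2)$ in $L^{p/2}$. The same holds for $\partial_s^2D(s)$, $s\in[1,2]$. We apply \eqref{heat2} repeatedly with $r=p/2$, starting from $\nabla q_1$ and from $D$. Recalling that $q_2=D+\frac\xi4q_1$, we find that
\begin{equation}\label{smallfields}
\nabla q_1,\ \nabla^2q_1,\ \nabla^3q_1,\ \nabla q_2,\ \nabla^2q_2,\ \Delta D\quad\text{are }o(a^2)\text{ in }L^{p/2}.
\end{equation}
Lemma \ref{concentration} at the scale $st$ shows that $\sup_{s\in[1,2]}\|D(s)\|_{p/2}=o(a^2)$. Taylor's formula in $s$ then gives $\|\dot D\|_{p/2}=o(a^2)$. Finally, the identity $\E[\Delta|G|^p]=0$ means that $\E[w\Delta q_1]=-2(p-2)\E[w|He|^2]$. Hence $\E[w\rho_1]=o(a^p)$.

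To treat $\rho_2$, let $M:=(G\cdot\nabla)H$ and $N:=\sum_{i,j,k,l}H_{ij}G_kG_l\,\partial_{ijkl}\vartheta_1$. Differentiation gives
\begin{equation}
\begin{gathered}
\tfrac12\nabla^2q_1=H^2+M,\qquad\tfrac12\nabla^2q_2:(G\otimes G)=|M|^2+N,\\
\tfrac12\nabla^3q_1:(H\otimes G)=2M:H^2+\tfrac14\nabla q_1\cdot\nabla q_2+N.
\end{gathered}
\end{equation}
Eliminating $N$ and $H^2$, we arrive at
\begin{equation}
3|M|^2=\tfrac12\nabla^2q_2:(G\otimes G)-\tfrac12\nabla^3q_1:(H\otimes G)+\nabla^2q_1:M+\tfrac14\nabla q_1\cdot\nabla q_2.
\end{equation}
Each summand is the product of a field from \eqref{smallfields} and a field that is $O(a^2)$ in $L^{p/2}$. Thus $\|M\|_{p/2}=o(a^2)$. At the origin, $|M|=|G||\partial_eH|$. With $\beta:=\min(p-2,1)>0$, H\"older's inequality yields
\begin{equation}
\E[w|\partial_eH|^2]\leq\E\big[|M|^\beta(|G|+|\nabla H|)^{p-2\beta}\big]=o(a^p).
\end{equation}
Every term of $\rho_2$ contains a factor $He$ or $\partial_eH$. By \eqref{He}, \eqref{jets} and the Cauchy--Schwarz inequality, $\E[w\rho_2]=o(a^p)$.
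\end{proof}

\section{Main Result}\label{main}
We can now return to the structure functions. By Proposition \ref{existence}, the following theorem applies to every vanishing-diffusivity limit of the stationary solutions to \eqref{spde}.

\begin{theorem}[Anomalous Exponents]\label{theorem}
Let Assumption \ref{ass} hold, let $p>2$ be real, and let $\zeta_p^\pm$ be the exponents \eqref{exponents} of a stationary state.
\begin{enumerate}[label={(\roman*)}]
\item For every $d\geq2$, there are $\xi_0,C>0$, depending only on $d$ and $p$, such that
\begin{equation}
\Big|\zeta_p^\pm-\frac{p(2-\xi)}2+\frac{p(p-2)}{2(d+2)}\,\xi\Big|\leq C\xi^2\qquad\text{for all }\xi\in(0,\xi_0].
\end{equation}
\item For every $\xi\in(0,2)$, and for any choice of $\omega$, $\chi$ and the stationary state in each dimension,
\begin{equation}
\lim_{d\to\infty}d\,\Big(\frac{p(2-\xi)}2-\zeta_p^\pm\Big)=\frac{p(p-2)}2\,\xi.
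\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\beta:=\varepsilon(d+p)/4$. By Propositions \ref{smallprop} and \ref{largeprop}, the limit points of $-ta'/a$ as $t\to0$ differ from $\beta$ by $O(\xi^2)$ in the first case and by $o(1/d)$ in the second. Since $\beta$ tends to $0$ and to $\xi/4$, respectively, they are eventually smaller than $1/2$. Lemma \ref{reduction} shows that, up to errors of the same order, both exponents equal
\begin{equation}
p(1-2\beta)=p-\frac{p(d+p)}{2(d+2)}\,\xi=\frac{p(2-\xi)}2-\frac{p(p-2)}{2(d+2)}\,\xi.
\end{equation}
This proves both claims.
\end{proof}

\begin{remark}
The first order coefficients depend neither on the forcing nor on the infrared cutoff. Part (i) also rules out, for small $\xi$, the closure formula proposed in \cite{K94}. For $d=3$ and $\xi\to0$, that formula gives $\zeta_4\to3$, whereas $\zeta_4^\pm\to4$.
\end{remark}

\end{document}
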